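\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Rational Fourier multipliers from $L^p$ to $L^q$ in two variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $m$ be a locally integrable rational function on $\RR^2$ and let $1<p<q<\infty$. We prove that $m$ is a Fourier multiplier from $L^p$ to $L^q$ if and only if $m(D)$ and its adjoint are bounded on the wave packets obtained from one bump function by affine changes of the frequency variables. No ellipticity, homogeneity or curvature is assumed, and the constants are uniform for bounded degree. We compute the norm, up to such constants, from the residues of $m$ along clusters of poles, and the admissible exponents, endpoints included, from the Newton--Puiseux expansions of the poles. We deduce a characterization of the real polynomials which satisfy a uniform Sobolev inequality of Kenig--Ruiz--Sogge type. In a range of exponents containing the dual pairs with $6/5\leq p<2$, we also characterize all the pairs of polynomials such that $\|P(D)u\|_q\leq C\|Q(D)u\|_p$.
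\end{abstract}
\maketitle

\section*{Introduction}

Let $P(D)$ and $Q(D)$ be differential operators with constant coefficients on $\RR^n$. The study of the inequality $\|P(D)u\|_q\leq C\|Q(D)u\|_p$ leads to the problem of deciding when the rational function $m=P/Q$ is a Fourier multiplier from $L^p$ to $L^q$. For $1<p\leq 2\leq q<\infty$, H\"ormander in \cite{Ho60} gave a sufficient condition, in terms of the measure of the sets $\{|m|>h\}$. It is not necessary. Littman, McCarthy and Rivi\`ere in \cite{LMR}, and then Kenig and Tomas in \cite{KT} (see also \cite{Ruiz}), showed that the geometry of the symbol matters: for instance, the bounded inverse of a polynomial may fail to be a multiplier of $L^p$ for every $p\neq2$.

For $p<q$, sharp results are known for particular classes of symbols. Kenig, Ruiz and Sogge in \cite{KRS} proved Sobolev inequalities for second order operators which are uniform in the lower order terms. Their work was extended by Guti\'errez in \cite{Gu} and by Jeong--Kwon--Lee in \cite{JKL}. Sikora--Yan--Yao in \cite{SYY} treated homogeneous elliptic symbols whose level sets have non-zero Gaussian curvature, and Schippa in \cite{Sc} allowed the curvature to vanish, under transversality assumptions, in dimension three. In the plane, Bak in \cite{Bak} found the exact range for the Bochner--Riesz operators of negative order. Kwon--Lee in \cite{KL} found the size of the resolvent of the planar Laplacian for all $p<q$ outside two segments. To our knowledge, no necessary and sufficient condition was known for a general rational function, even in two variables.

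In this article we solve this problem for $n=2$ and all $1<p<q<\infty$. The polynomials have complex coefficients, and the curves $P=0$ and $Q=0$ may have arbitrary singularities, at finite distance or at infinity. We use clusters of Puiseux roots, as Phong--Stein did for oscillatory integrals in \cite{PS}, the theorem of Carleson--Sj\"olin \cite{CS,Ho73}, and a summation by bilinear estimates in the spirit of Stovall \cite{St}.

More precisely, in Theorem \ref{main} we show that the norm of $m$ is comparable to the constant obtained by testing on wave packets, and also to an explicit expression in the residues of $m$. A characterization by a single test function was found for radial multipliers in high dimensions by Heo--Nazarov--Seeger in \cite{HNS}; here the affine group takes the place of the dilations. In Theorem \ref{exponents} we turn our characterization into finitely many linear inequalities on $(1/p,1/q)$. Since the constants in Theorem \ref{main} do not depend on the coefficients, we can also treat symbols which vanish along real curves. This gives Theorem \ref{sobolev} on Sobolev inequalities, and Theorem \ref{resolvent} on uniform resolvent estimates for an arbitrary real polynomial.

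\section{Newton polygons of algebraic functions}

We write $A\lesssim B$ if $A\leq CB$, where $C$ depends only on the degrees, on the exponents and on fixed cutoff functions. We write $A\approx B$ if $A\lesssim B\lesssim A$. The symbols $O(1)$ and $\eps>0$ in estimates have the same uniformity.

\begin{defn}
Let $J\subset\RR$ be an open interval. A real analytic function $g\colon J\to\CC$ is \emph{algebraic of degree at most $d$} if $A(x,g(x))=0$ for a non-zero $A\in\CC[x,Y]$ of total degree at most $d$.
\end{defn}

Sums, products, quotients without poles, complex conjugates and derivatives of such functions are algebraic of degree $O(1)$. If $g\neq0$, we can take $A$ irreducible with $A(x,0)\neq0$, so $g$ has at most $d$ zeros.

\begin{defn}
Let $I$ be a bounded interval with centre $x_I$.
\begin{itemize}
\item A function $g$ is \emph{almost constant} on $I$ if $g|_I$ extends holomorphically to the disc $|z-x_I|<10|I|$ and satisfies $|g(z)-g(x_I)|\leq|g(x_I)|/10$ there.
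\item A function $g$ is \emph{tame} on $I$ if $|g^{(\alpha)}|\lesssim_\alpha|I|^{-\alpha}$ for all $\alpha\geq0$. By Cauchy's inequalities, an almost constant function with $|g(x_I)|\lesssim1$ is tame.
\item A \emph{chain} of ratio $\beta>1$ is a family of intervals $I_j=x_0+c\cdot(\beta^j,\beta^{j+1})$, where $c\in\RR\setminus\{0\}$ and $j$ runs over a set of consecutive integers.
\end{itemize}
\end{defn}

For polynomials, decompositions like the next one go back to Carbery--Ricci--Wright \cite{CRW}.

\begin{lem}\label{newton}
There is $\beta_0\in(1,2]$, depending only on $d$, with the following property. Let $\G$ be a set of at most $d$ algebraic functions on $J$, of degree at most $d$. Then $J$ is, up to a countable set, a disjoint union of $O(1)$ chains, each reduced to one interval or of ratio in $[\beta_0^{1/2},\beta_0]$, such that:
\begin{enumerate}
\item every $g\in\G$ is almost constant on every interval $I$ of every chain;
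\item along a chain, every non-zero $g\in\G$ satisfies $|g(x_I)|\approx c_g|I|^{e_g}$, where $c_g>0$ and $e_g$ is a rational number with numerator and denominator $O(1)$;
\item $|I|\approx|x_I-x_0|$ near a finite end $x_0$ of $J$, and $|I|\approx|x_I|$ near an infinite end.
\end{enumerate}
\end{lem}

\begin{proof}
For each non-zero $g\in\G$, take an irreducible equation $\sum_ia_i(x)g^i=0$. Let $Z\subset\CC$ consist of $0$, the finite ends of $J$, and the zeros of the non-zero $a_i$ and of the discriminants. We cut $J$ at $O(1)$ points so that, on each piece:
\begin{itemize}
\item the point $x_0$ of $\re Z$ nearest to $x$ is fixed, and so is the sign of $x-x_0$;
\item with $X=|x-x_0|$, the sign of $X-|z-x_0|$ is fixed for each $z\in Z$;
\item the ordering of the numbers $|a_i(x)g(x)^i|$ is fixed.
\end{itemize}
The last condition can be met because the differences of their squares are algebraic.

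If $\zeta\in\CC$ and $|\zeta-x|\leq X/2$, then $|\zeta-z|\approx\max(X,|z-x_0|)$ for $z\in Z$. Hence $|a_i(\zeta)|\approx c_iX^{n_i}$, with $c_i$ and $n_i$ fixed on the piece. The two largest terms of the equation are comparable. So $|g(x)|\approx cX^e$ on the piece, where $e=(n_i-n_l)/(l-i)$ for a fixed pair $i\neq l$.

The function $g$ continues holomorphically, without zeros, to the disc $|\zeta-x|\leq X/2$. At each point of this disc, the same argument shows that $|g(\zeta)|$ is comparable to one of $O(1)$ numbers independent of $\zeta$. By connectedness $|g(\zeta)|\approx|g(x)|$. Therefore $|g(\zeta)/g(x)-1|\lesssim|\zeta-x|/X$ for $|\zeta-x|\leq X/4$. We conclude by subdividing each piece geometrically with respect to $x_0$, with $\beta_0$ close enough to $1$.
\end{proof}

\begin{lem}\label{angles}
Let $\varphi$ be real and algebraic of degree at most $d$, with $\varphi''\in\G\setminus\{0\}$. Along a chain, the numbers $\theta_j=|\varphi''(x_{I_j})||I_j|$ satisfy
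\[\min(\theta_j,\theta_l)\lesssim2^{-\eps|j-l|}\max(\theta_j,\theta_l).\]
\end{lem}

\begin{proof}
If $e_{\varphi''}\neq-1$, this follows from Lemma \ref{newton}(2). If $e_{\varphi''}=-1$, we show that the chain has $O(1)$ intervals. Fix a point $x_1$ of the chain and put $G=\varphi'-\varphi'(x_1)$ and $v=\log(|x-x_0|/|x_1-x_0|)$. Since $\varphi''$ has constant sign, $|G|\approx cv$ for $v\geq1$.

In a polynomial relation between $x-x_0$ and $G$, the two largest monomials are comparable. So each value $v\geq1$ taken on the chain satisfies one of $O(1)$ inequalities
\[|n_1v+n_2\log v-c'|\lesssim1,\]
with bounded integers $(n_1,n_2)\neq(0,0)$. Each of them defines a subset of $[1,\infty)$ of measure $O(1)$ for $dv/v$. Hence $v\lesssim1$.
\end{proof}

\section{Analytic setting}

\subsection{Multipliers}
We denote by $\xi=(x,y)$ the frequency variables, by $(s,t)$ the space variables, and by $g^\vee$ the inverse Fourier transform. For $m\in L^1_{\rm loc}(\RR^2)$, we put $m(D)f=(m\hat f)^\vee$. We denote by $\|m\|_{p,q}\in[0,\infty]$ the best constant in $\|m(D)f\|_q\leq C\|f\|_p$ for $\hat f\in C_c^\infty$.

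\begin{notation}
Throughout, $1<p<q<\infty$ and
\[\sigma=\frac1p-\frac1q,\qquad r=\min(q,p'),\qquad\gamma=\min\Big(\frac{3\sigma}2,\ \frac32-\frac2r\Big).\]
We have $-1/2<\gamma<3/2$. The pair $(p,q)$ is \emph{critical} if $r=4$ and $\sigma\geq2/3$. Thus $\gamma=1$ if and only if either $(p,q)$ is critical, or $\sigma=2/3$ and $r>4$.
\end{notation}

These three numbers are the same for the dual pair $(q',p')$. For an invertible affine map $L$ we have
\begin{equation}\label{invariance}
\|m\|_{p,q}=\|m\|_{q',p'}=|\det L|^\sigma\|m\circ L\|_{p,q}.
\end{equation}
Let $\pi_I$ be the operator with symbol $\mathbf 1_I(x)$. For the chains of Lemma \ref{newton}, the Littlewood--Paley theorem in the first variable \cite[Ch.~IV]{Stein} gives
\begin{equation}\label{LP}
\big\|\,\|\pi_If\|_p\big\|_{\ell^{\max(p,2)}}\lesssim\|f\|_p,\qquad
\Big\|\sum_I\pi_Ig_I\Big\|_q\lesssim\big\|\,\|g_I\|_q\big\|_{\ell^2}\quad\text{if }q\geq2.
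\end{equation}

\subsection{Oscillatory integrals}

\begin{thm}[{\cite{CS}, \cite[Theorem 1.2]{Ho73}}]\label{CSH}
Let $a\in C_c^\infty(\RR^2\times\RR)$. Let $\Phi(z,s)$ be real and smooth near the support of $a$, and assume that $\det(\partial_s\nabla_z\Phi,\partial_s^2\nabla_z\Phi)\neq0$ there. If $q>4$, $1/p+3/q=1$ and $0<\delta\leq1$, then
\[\Big\|\int e^{i\Phi(z,s)/\delta}a(z,s)f(s)\,ds\Big\|_{L^q(\RR^2)}\leq C\delta^{2/q}\|f\|_{L^p(\RR)}.\]
The constant is controlled by $q$, the size of the support, finitely many derivatives of $a$ and $\Phi$, and a lower bound for the modulus of the determinant.
\end{thm}

\subsection{Summation}
We need two standard facts. The first is due to Bourgain \cite{Bo}.

\begin{lem}\label{bourgain}
Let $T_k$ be finitely many operators with $\|T_k\|_{p_0\to q_0}\leq2^{\eps k}$ and $\|T_k\|_{p_1\to q_1}\leq2^{-\eps k}$. Then $\sum T_k$ is of restricted weak type at the midpoint of $(1/p_0,1/q_0)$ and $(1/p_1,1/q_1)$, with a constant independent of the number of terms.
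\end{lem}

\begin{proof}
Pair with two characteristic functions and use $\sum_k\min(2^{\eps k}A,2^{-\eps k}A')\lesssim\sqrt{AA'}$.
\end{proof}

\begin{lem}\label{ortho}
Let $2\leq q<\infty$. If $\|g_jg_l\|_{q/2}\leq2^{-\eps|j-l|}c_jc_l$ for all $j,l$, then $\|\sum|g_j|\|_q\lesssim(\sum c_j^q)^{1/q}$.
\end{lem}

\begin{proof}
Take an integer $n\geq q$ and expand the right side of $(\sum|g_j|)^q\leq(\sum|g_j|^{q/n})^n$. For $j_1\leq\dots\leq j_n$, apply H\"older's inequality with $g_{j_1}g_{j_n}$ as one factor. It gives
\[\int\prod_i|g_{j_i}|^{q/n}\leq2^{-\eps q(j_n-j_1)/n}\max_ic_{j_i}^q,\]
and the result follows by summation.
\end{proof}

\section{The norm of a rational multiplier}

\subsection{Setting}\label{setting}
Let $m=P/Q\neq0$ be locally integrable, where $P,Q\in\CC[x,y]$ are coprime and of degree at most $d$.
\begin{itemize}
\item Local integrability implies that the set of real zeros of $Q$ is finite, and then it has $O(1)$ points. We cut $\RR$ into $O(1)$ open intervals $J$ over which the distinct roots $\rho(x)$ of $Q(x,\cdot)$ are analytic, non-real and of constant multiplicity $n_\rho$. We call these functions the \emph{poles}.
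\item A \emph{marked group} over $J$ is a pair $(S,\varphi)$, where $S$ is a non-empty set of poles lying on the same side of the real axis, and $\varphi$ is the real part of some pole. Its \emph{radius} and its \emph{separation} are
\[w_-=\max_{\rho\in S}|\rho-\varphi|,\qquad w_+=\min_{\rho\in S,\ \rho'\notin S}|\rho-\rho'|.\]
Here $\rho'$ runs over the poles on the same side as $S$, and $\min\emptyset=\infty$. Its \emph{moments} are
\[\mu_l(x)=\sum_{\rho\in S}\Res_{y=\rho(x)}\,(y-\varphi(x))^l\,m(x,y),\qquad0\leq l\leq d.\]
\item Let $\G$ consist of all the moments and of the functions $\rho-\rho'$, $\rho-\re\rho'$ and $(\re\rho)''$, for all poles $\rho,\rho'$. These are $O(1)$ algebraic functions of degree $O(1)$. After $O(1)$ further cuts, the non-zero ones do not vanish on $J$. We apply Lemma \ref{newton} to $\G$ on each $J$. From now on, $I$ is an interval of one of the resulting chains.
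\end{itemize}

\subsection{Wave packets}
We fix $\chi\in C_c^\infty((-2,2)^2)$ with $0\leq\chi\leq1$ and $\chi=1$ on $[-1,1]^2$.

\begin{defn}
The \emph{wave packet constant} of $m$ is
\[W(m)=\sup_L|\det L|^\sigma\,\big\|(\chi\cdot(m\circ L))^\vee\big\|_r,\]
where $L$ runs over the invertible affine maps of $\RR^2$.
\end{defn}

If $r=q$, this is a constant multiple of the supremum of $\|m(D)f\|_q/\|f\|_p$ over the functions with $\hat f=\chi\circ L^{-1}$. If $r=p'$, it is the same test for the dual pair.

\subsection{Residues}
For an interval $I$, a function $\varphi$ and $w>0$, we put
\begin{equation}\label{defN}
\kappa=|\varphi''(x_I)||I|^2,\qquad\kappa_w=\max(\kappa,w),\qquad N(w)=(|I|\kappa_w)^\sigma(w/\kappa_w)^\gamma.
\end{equation}
The $w$-neighbourhood of the graph of $\varphi$ over $I$ is comparable to a parallelogram if $w\geq\kappa$, and is a curved tube if $w<\kappa$. Note that $N(2^kw)\leq2^{3|k|/2}N(w)$ for $k\in\ZZ$.

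\begin{defn}
Let $C\geq2^{15d^2}$. A marked group is \emph{isolated at scale $w$} over $I$ if $w\in2^\ZZ$ and $w_-(x_I)/C\leq w\leq Cw_+(x_I)$. The \emph{residue constant} $\Lambda(m)$ is the supremum, over all $I$ and all marked groups, of:
\begin{itemize}
\item the numbers $w^{-l-1}|\mu_l(x_I)|N(w)$, where $0\leq l\leq d$ and the group is isolated at scale $w$;
\item only if $(p,q)$ is critical, the number $n^{1/4}(|I|\kappa)^\sigma|\mu_0(x_I)|/\kappa$, where $n\geq1$ is the number of scales $w<\kappa$ at which the group is isolated.
\end{itemize}
If $\deg_yP\geq\deg_yQ$, we put instead $\Lambda(m)=\infty$.
\end{defn}

\begin{thm}\label{main}
Let $1<p<q<\infty$, and let $m=P/Q$ be a non-zero locally integrable rational function on $\RR^2$, with $P$ and $Q$ of degree at most $d$. Then
\[\|m\|_{p,q}\approx W(m)\approx\Lambda(m),\]
with constants depending only on $d$, $p$, $q$, $\chi$ and $C$.
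\end{thm}

\begin{proof}
The inequality $W(m)\lesssim\|m\|_{p,q}$ follows from \eqref{invariance}. The two others are proved in section \ref{proofs}, as follows. The residue theorem expresses each moment of an isolated group as an integral of $m$ against a test function, which gives $\Lambda(m)\lesssim W(m)$ (Proposition \ref{lower}). Conversely, by merging the poles cluster by cluster, we write $m$ over $I$ as a sum of multipliers adapted to tubes (Proposition \ref{decomposition}). These are estimated in Proposition \ref{linear} and Lemmas \ref{bil1} and \ref{bil2}. Summing over the scales and the intervals gives $\|m\|_{p,q}\lesssim\Lambda(m)$ (Proposition \ref{upper}).
\end{proof}

\begin{rem}\leavevmode
\begin{itemize}
\item As the constants do not depend on the coefficients, the theorem gives two-sided bounds in families such as $(Q-z)^{-1}$. It applies entry by entry to systems.
\item If $Q$ has finitely many real zeros and $P/Q$ is locally integrable, then $\|P/Q\|_{p,q}$ is the best constant in $\|P(D)u\|_q\leq C\|Q(D)u\|_p$ for $\hat u\in C_c^\infty$. Indeed, since $p>1$, small neighbourhoods of these zeros can be removed from the spectrum of $f$ at a small cost in $L^p$.
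\item We make no claim for $p=q$, $p=1$ or $q=\infty$.
\end{itemize}
\end{rem}

\subsection{Admissible exponents}
Consider an end of one of the intervals $J$. At a finite end $x_0$, put $X=|x-x_0|$ and $\iota=1$. At an infinite end, put $X=1/|x|$ and $\iota=-1$. The Newton--Puiseux algorithm gives, for each $g\in\G$, an order $\ord g\in\mathbb Q\cup\{\infty\}$ such that $|g|$ is comparable to $X^{\ord g}$ as $X\to0$.

For a marked group, let $e_\pm$ be the order of $w_\pm$, with $e_+=-\infty$ if $w_+=\infty$, and let $k=\ord\varphi''+2\iota$. We put
\[\E_l(e)=\ord\mu_l-(l+1)e+\sigma\big(\iota+\min(e,k)\big)+\gamma\max(e-k,0).\]

\begin{thm}\label{exponents}
We have $\|m\|_{p,q}<\infty$ if and only if $\deg_yP<\deg_yQ$ and, at every end and for every marked group:
\begin{enumerate}
\item $\E_l(e)\geq0$ for $0\leq l\leq d$ and $e_+\leq e\leq e_-$;
\item $\E_0(e_-)>0$ if $(p,q)$ is critical and $e_->\max(e_+,k)$.
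\end{enumerate}
In particular, away from the two critical segments, the admissible points $(1/p,1/q)$ are those of a closed convex polygon with rational vertices, possibly degenerate or empty.
\end{thm}

\begin{proof}
In this proof the constants may depend on $m$. Assume $\deg_yP<\deg_yQ$. For the intervals $I$ which stay in a compact part of $J$, we have $w\gtrsim1$ at every isolating scale, while $|I|$, $\kappa$, $n$ and the moments are bounded. So these intervals give a bounded contribution to $\Lambda(m)$.

Near an end we have $|I|\approx X^\iota$, $\kappa\approx X^k$ and $w_\pm\approx X^{e_\pm}$. Take $C$ large, depending on $m$. For small $X$, the isolating scales are then, up to bounded factors, the numbers $X^e$ with $e_+\leq e\leq e_-$, and
\[w^{-l-1}|\mu_l(x_I)|N(w)\approx X^{\E_l(e)}\qquad\text{for }w\approx X^e.\]
If $e_->\max(e_+,k)$, then $n\approx\log(1/X)$, and the extra term in the critical case is comparable to $n^{1/4}X^{\E_0(e_-)}$. Otherwise $n$ is bounded, and the extra term is dominated by the others. The criterion now follows from Theorem \ref{main}.

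It is enough to check (1) at those of $e_-$, $e_+$, $k$ which are finite and lie in $[e_+,e_-]$. As the coefficient of $\gamma$ is non-negative, each condition amounts to two linear inequalities with rational coefficients.
\end{proof}

\begin{example}
Let $n\geq3$ and $m=(y-x^2-ix^n)^{-1}$. For even $n$, this inverts a Schr\"odinger operator with a dissipation of order $n$. There is one pole, $\rho=x^2+ix^n$, with $\varphi=x^2$, $\mu_l=(ix^n)^l$ and $e_+=-\infty$. The strongest conditions come from $l=0$.

$\bullet$ At $x=0$ we have $k=2$ and $e_-=n$. Then $\E_0(2)=3\sigma-2$ and $\E_0(n)=3\sigma+(n-2)\gamma-n$.

$\bullet$ At infinity we have $k=-2$ and $e_-=-n$. Then $\E_0(-n)=n-(n+1)\sigma$.

Hence $m$ is a multiplier from $L^p$ to $L^q$ if and only if
\[\frac23\leq\sigma\leq\frac n{n+1},\qquad(n-2)\Big(\frac2r-\frac12\Big)\leq3\sigma-2,\qquad(\sigma,r)\neq\Big(\frac23,4\Big).\]
\end{example}

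\section{Sobolev inequalities and resolvent estimates}

In this section $C=2^{15d^2}$ in the definition of $\Lambda(m)$, and $R$ runs over the parallelograms of $\RR^2$.

\begin{defn}
We put
\[K(m)=\sup_R|R|^\sigma\operatorname*{ess\,inf}_R|m|,\qquad M(m)=\sup_{R,\ h>0}h\,|R|^{\sigma-1}\,|\{\xi\in R: |m(\xi)|\geq h\}|.\]
A pair $(p,q)$ is in the \emph{Knapp range} if it is not critical and $\gamma=3\sigma/2\leq1$. Explicitly,
\[0<\frac1p-\frac1q\leq\frac23,\quad\frac1p+\frac3q\geq1,\quad\frac3p+\frac1q\leq3,\quad(p,q)\neq\Big(\frac43,12\Big),\Big(\frac{12}{11},4\Big).\]
\end{defn}

\begin{lem}\label{density}
Let $P,Q$ be non-zero polynomials of degree at most $d$, and let $F\subset R$ satisfy $|F|\gtrsim|R|$. There are $\xi_0\in F$ with $P(\xi_0)Q(\xi_0)\neq0$ and an affine map $L$ with $|\det L|\approx|R|$, such that $(P\circ L)/P(\xi_0)$ and $(Q\circ L)/Q(\xi_0)$ are within $1/10$ of $1$ on $[-2,2]^2$.
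\end{lem}

\begin{proof}
We may assume that $R$ is the unit square and $\sup_R|P|=\sup_R|Q|=1$. The subset of $R$ where $\min(|P|,|Q|)<\eps$ has measure tending to $0$ with $\eps$, uniformly in $P$ and $Q$. So $|P(\xi_0)|,|Q(\xi_0)|\gtrsim1$ for some $\xi_0\in F$. The gradients are bounded near $R$, and we take $L(\xi)=\xi_0+c\xi$ with a small constant $c$.
\end{proof}

\begin{prop}\label{size}
Let $m$ be as in section \ref{setting}. In the Knapp range, $\|m\|_{p,q}\lesssim K(m)$. If $r>4$, then $\|m\|_{p,q}\lesssim M(m)$.
\end{prop}

\begin{proof}
If $\deg_yP\geq\deg_yQ$, then $|m|$ is bounded below on a half-strip and $K(m)=M(m)=\infty$. Otherwise, let $(S,\varphi)$ be isolated at scale $w$ over $I$, and let $h=w^{-l-1}|\mu_l(x_I)|$. The pair $(p,q)$ is not critical, so by Theorem \ref{main} it suffices to bound $hN(w)$. For $\rho\in S$ put $w_\rho=|\im\rho(x_I)|\lesssim w$.

Fix $x\in I$. Around each $\rho(x)$, $\rho\in S$, choose a circle $\Gamma_\rho$ of radius in $[cw_\rho,2cw_\rho]$ whose distance to every pole is $\gtrsim w_\rho$. For a small constant $c$, the corresponding discs contain no pole outside $S$. Integrating over the boundary of their union, we find $\rho\in S$ such that
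\[\max_{\Gamma_\rho}|m(x,\cdot)|\gtrsim h_\rho:=hw/w_\rho.\]
Now let $y$ be real with $|y-\re\rho(x)|\leq w_\rho$. Comparing linear factors, we get $|Q(x,y)|\lesssim\min_{\Gamma_\rho}|Q(x,\cdot)|$. In the same way, $|P(x,y)|\gtrsim\max_{\Gamma_\rho}|P(x,\cdot)|$ whenever $y$ is at distance $\gtrsim w_\rho$ from the zeros of $P(x,\cdot)$, hence for at least half of these $y$. Letting $x$ vary, we obtain one $\rho\in S$ such that $|m|\gtrsim h_\rho$ on a subset $F$ of density $\gtrsim1$ in the tube
\[T=\{x\in I,\ |y-\re\rho(x)|\leq w_\rho\}.\]

Put $\gamma_0=\min(1,3\sigma/2)$. In both cases of the statement $\gamma_0\leq\gamma$. Let $\kappa'$ and $N'$ be defined by \eqref{defN} with $\re\rho$ and $\gamma_0$ in place of $\varphi$ and $\gamma$. Put $\delta=w_\rho/\max(\kappa',w_\rho)$ and $A=|I|\max(\kappa',w_\rho)$.

The tube $T$ is covered by $O(\delta^{-1/2})$ parallelograms of area $\approx A\delta^{3/2}$, and $F$ has density $\gtrsim1$ in one of them. By Lemma \ref{density},
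\[h_\rho A^\sigma\delta^{3\sigma/2}\lesssim K(m)\leq M(m).\]
Moreover $T$ lies in one parallelogram of area $\approx A$, so $h_\rho A^\sigma\delta\lesssim M(m)$. Thus $h_\rho N'(w_\rho)$ is $\lesssim K(m)$ in the Knapp range, and $\lesssim M(m)$ if $r>4$.

Finally, $(\rho-\varphi)/w$ is tame, so $|\kappa-\kappa'|\lesssim w$ and $N(w)\lesssim N'(w)$. The function $N'(w)/w$ is non-increasing. Hence $hN(w)\lesssim h_\rho N'(w_\rho)$.
\end{proof}

\begin{thm}\label{sobolev}
Let $(p,q)$ be in the Knapp range. Let $P,Q\in\CC[x,y]$ be arbitrary non-zero polynomials of degree at most $d$. The best constant $A\in[0,\infty]$ in
\[\|P(D)u\|_q\leq A\,\|Q(D)u\|_p,\qquad u\in\mathcal S(\RR^2),\]
satisfies $A\approx K(P/Q)$.
\end{thm}

\begin{proof}
Given $R$, apply Lemma \ref{density} with $F=R$ and take $\hat u=\chi\circ L^{-1}$. By equivalence of norms on polynomials of degree at most $d$,
\[\|P(D)u\|_q\approx|P(\xi_0)||R|^{1-1/q},\qquad\|Q(D)u\|_p\approx|Q(\xi_0)||R|^{1-1/p}.\]
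So $K(P/Q)\lesssim A$.

Conversely, for $\eta>0$ the function $m_\eta=P\overline Q/(|Q|^2+\eta)$ is smooth and rational, and $|m_\eta|\leq|P/Q|$. By Proposition \ref{size}, $\|m_\eta\|_{p,q}\lesssim K(P/Q)$. As $\eta\to0$, $m_\eta(D)Q(D)u$ tends uniformly to $P(D)u$, and we conclude by Fatou's lemma.
\end{proof}

For a real polynomial $Q$ and $\lambda\in\RR$, we put
\[O_Q(\lambda)=\sup_{R,\ \eta>0}\frac{|\{\xi\in R:|Q(\xi)-\lambda|\leq\eta\}|}{\eta\,|R|^{1-\sigma}}.\]
This is a condition of the type used by Oberlin in \cite{Ob} for measures.

\begin{thm}\label{resolvent}
Let $Q\in\RR[x,y]$ be non-constant and let $1<p<q<\infty$.
\begin{enumerate}
\item If $p<4/3$ and $q>4$, then $\sup_{\eta\neq0}\|(Q-\lambda-i\eta)^{-1}\|_{p,q}\approx O_Q(\lambda)$ for every $\lambda\in\RR$.
\item There is $A<\infty$ such that $\|u\|_q\leq A\|(Q(D)-z)u\|_p$ for all $z\in\CC$ and $u\in\mathcal S(\RR^2)$ if and only if $p<4/3$, $q>4$ and $\sup_\lambda O_Q(\lambda)<\infty$.
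\end{enumerate}
\end{thm}

\begin{proof}
(1) Let $m=(Q-\lambda-i\eta)^{-1}$. We have $\{|m|\geq h\}\subset\{|Q-\lambda|\leq1/h\}$, so $M(m)\leq O_Q(\lambda)$, and Proposition \ref{size} gives the upper bound. Conversely, $\im m$ has constant sign, and $|\im m|\geq1/(2|\eta|)$ where $|Q-\lambda|\leq|\eta|$. If $L$ maps $[-1,1]^2$ onto $R$, Bernstein's inequality gives
\[W(m)\gtrsim|R|^\sigma\Big|\int\chi\cdot(m\circ L)\Big|\gtrsim|R|^{\sigma-1}|\eta|^{-1}\,|\{\xi\in R:|Q(\xi)-\lambda|\leq|\eta|\}|.\]

(2) For non-real $z$ the operator $Q(D)-z$ is bijective on $\mathcal S$, and real $z$ are reached by a limit. By (1), it remains to show that the inequality forces $r>4$. Choose a small regular arc of a level set $\{Q=\lambda\}$ which either is a segment or has non-zero curvature. Let $\chi\circ L^{-1}$ be a small cutoff centred on it. As $\eta\to0^+$, $(\chi\circ L^{-1})\im m$ tends to a non-zero smooth measure $\nu\geq0$ on the arc. If $W(m)$ stays bounded, then $\nu^\vee\in L^r$ by Fatou's lemma. For a segment this is impossible. Otherwise, by stationary phase, $|\nu^\vee(s,t)|\geq c|(s,t)|^{-1/2}$ at infinity in an open cone, so $r>4$.
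\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofs}

We keep the notation of section \ref{setting}. The constants may now depend on $C$.

\subsection{Elementary multipliers}

\begin{defn}
A \emph{profile} on $I$ is a function $\psi(x,u)=\int\tilde\psi(x,\tau)e^{-iu\tau}d\tau$, where $\tilde\psi$ is supported in $|\tau|\approx1$ and $|\partial_x^\alpha\partial_\tau^{\alpha'}\tilde\psi|\lesssim_{\alpha,\alpha'}|I|^{-\alpha}$. Let $\varphi$ be the real part of a pole. An \emph{elementary multiplier of width $w$ along $\varphi$ over $I$} is a function
\[B(x,y)=\mathbf 1_I(x)\,\psi\Big(x,\frac{y-\varphi(x)}w\Big).\]
It is \emph{flat} if $w\geq\kappa$, and \emph{curved} if $w<\kappa$.
\end{defn}

We normalize by the affine map
\begin{equation}\label{normalize}
L(x,y)=\big(x_I+|I|x,\ \varphi(x_I)+\varphi'(x_I)|I|x+\kappa_wy\big),
\end{equation}
whose determinant is $|I|\kappa_w$. The interval becomes $(-1/2,1/2)$, the width becomes $\delta=w/\kappa_w\leq1$, and $\varphi$ becomes bounded in $C^\infty([-3,3])$. In the curved case we also have $|\varphi''|\approx1$.

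\begin{prop}\label{linear}
For all $1<p<q<\infty$, an elementary multiplier of width $w$ satisfies $\|B\|_{p,q}\lesssim N(w)$.
\end{prop}

\begin{proof}
After normalization we must prove the bound $\delta^\gamma$. Since $\pi_I$ is bounded on $L^p$, we may drop the factor $\mathbf 1_I$ and extend $\tilde\psi$ smoothly, with support in $|x|\leq1$. The kernel is then a constant multiple of
\[\mathcal K(s,t)=\delta\int\tilde\psi(x,\delta t)e^{i(xs+\varphi(x)t)}dx.\]
It vanishes unless $|t|\approx1/\delta$. If $\delta=1$, it is bounded in $\mathcal S$ and we use Young's inequality.

If $\delta<1$, put $z=\delta(s,t)$. Stationary phase gives
\[\mathcal K=\delta^{3/2}a(z)e^{i\Phi(z)/\delta}+O\big(\delta^{10}(1+|z|)^{-10}\big),\qquad\Phi(z)=z_1x_*+z_2\varphi(x_*),\]
where $\varphi'(x_*)=-z_1/z_2$. The amplitude $a$ is bounded in $C^\infty$, and is supported where $|z_2|\approx1$ and $|x_*|\leq2$. In particular, for all $\delta\leq1$,
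\begin{equation}\label{kernel}
\|\mathcal K\|_\nu\lesssim\delta^{3/2-2/\nu},\qquad1\leq\nu\leq\infty.
\end{equation}

We have $\nabla\Phi=(x_*,\varphi(x_*))$. Hence $\det(\partial_1\nabla\Phi,\partial_1^2\nabla\Phi)=(\partial_1x_*)^3\varphi''(x_*)$, which has modulus $\approx1$. Assume $q>4$ and $1/p+3/q=1$. We apply Theorem \ref{CSH} to the phase $\Phi(z-z')$ with $z_2'$ fixed, integrate in $z_2'$ over a unit interval, and sum over unit squares using $p\leq q$. This shows that convolution with $ae^{i\Phi/\delta}$ has norm $\lesssim\delta^{2/q}$. After rescaling, convolution with $\mathcal K$ has norm
\[\lesssim\delta^{3/2}\,\delta^{2\sigma-2}\,\delta^{2/q}=\delta^{2/p-1/2}=\delta^{3\sigma/2}.\]

By \eqref{kernel}, its norm on $L^\infty$ is $\lesssim\delta^{-1/2}$. Interpolation gives the bound $\delta^{2/p-1/2}$ whenever $1/p+3/q\leq1$. Duality gives $\delta^{3/2-2/q}$ whenever $3/p+1/q\geq3$. Between these two regions, interpolation at fixed $\sigma$ gives $\delta^{3\sigma/2}$. In each case the exponent is $\gamma$.
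\end{proof}

\subsection{Two bilinear estimates}

\begin{lem}\label{bil1}
Let $2<p<q<\infty$. Let $B$ and $B'$ be elementary along the same $\varphi$, over intervals $I=I_j$ and $I'=I_l$ of one chain, with widths $w,w'$ and with weights $N,N'$ given by \eqref{defN}. If both are flat or both are curved, then
\[\|B(D)f\cdot B'(D)g\|_{q/2}\lesssim2^{-\eps|j-l|}NN'\|f\|_p\|g\|_p.\]
\end{lem}

\begin{proof}
Without the factor $2^{-\eps|j-l|}$, this follows from H\"older's inequality and Proposition \ref{linear}. So we may assume $|j-l|\geq2$. The functions $3\sigma/2$ and $2/p-1/2$ agree at $(1/2,1/6)$. Hence $\gamma$ is affine on the segment which starts at $(1/2,1/6)$ and ends slightly beyond $(1/p,1/q)$. By bilinear interpolation it suffices to treat $(p,q)=(2,6)$, where $\sigma=1/3$ and $\gamma=1/2$.

Let $\|f\|_2=\|g\|_2=1$ and $V=\sup(|B|^2*|B'|^2)$. By Cauchy--Schwarz, the product has $L^2$ norm $\lesssim V^{1/2}$ and $L^\infty$ norm $\lesssim(|I||I'|ww')^{1/2}$. So its $L^3$ norm is
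\begin{equation}\label{L3}
\lesssim V^{1/3}(|I||I'|ww')^{1/6}.
\end{equation}
Integrating first in $y$, we get
\[(|B|^2*|B'|^2)(X,Y)\leq\int_{I\cap(X-I')}\omega\big(Y-\varphi(x)-\varphi(X-x)\big)\,dx,\]
with $0\leq\omega\lesssim\min(w,w')$ and $\int\omega\lesssim ww'$.

$\bullet$ In the flat case we use $V\lesssim\min(|I|,|I'|)\min(w,w')$. As $N=(|I|w)^{1/3}$, the bound \eqref{L3} is $\lesssim NN'\big(\min(|I|,|I'|)/\max(|I|,|I'|)\big)^{1/6}$.

$\bullet$ In the curved case, $\varphi''$ has constant sign and at least one interval of the chain lies between $I$ and $I'$. So $|\varphi'(x)-\varphi'(X-x)|\gtrsim\max(\theta_j,\theta_l)$ in the integral, and $V\lesssim ww'/\max(\theta_j,\theta_l)$. As $N=w^{1/2}(|I|/\theta_j)^{1/6}$, the bound \eqref{L3} is $\lesssim NN'\big(\min(\theta_j,\theta_l)/\max(\theta_j,\theta_l)\big)^{1/6}$. We conclude by Lemma \ref{angles}.
\end{proof}

\begin{lem}\label{bil2}
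Let $q=4$ and $1<p\leq12/11$. Let $B$ and $B'$ be curved elementary multipliers along the same $\varphi$ over the same $I$, with widths $w\geq w'$. Then
\[\|B(D)f\cdot B'(D)g\|_{q/2}\lesssim(w'/w)^\eps N(w)N(w')\|f\|_p\|g\|_p.\]
\end{lem}

\begin{proof}
The functions $3\sigma/2$ and $3/2-2/q$ agree at $(5/6,1/2)$. By the same interpolation, it suffices to treat $(p,q)=(6/5,2)$, where $\gamma=1/2$. We normalize by \eqref{normalize}, so that the widths become $\delta\geq\delta'$.

The function $B(D)f(\cdot,t)$ depends only on the restriction $f_t$ of $f$ to a strip $|t'-t|\lesssim1/\delta$. Put $u=(y-\varphi(x))/\delta$. The multiplier $B_1=(u+i)B$ is again elementary. By Plancherel's theorem in $s$, Cauchy--Schwarz in $y$ and Proposition \ref{linear},
\[\|B(D)f(\cdot,t)\|_{L^2_s}\lesssim\delta^{1/2}\|B_1(D)f_t\|_2\lesssim\delta\|f_t\|_{6/5}.\]
Young's inequality in $t$ then gives $\|B(D)f\|_{L^\nu_tL^2_s}\lesssim\delta^{1-1/\nu}\|f\|_{6/5}$ for $\nu\geq6/5$. We take $\nu=6/5$ for $B$ and $\nu=6$ for $B'$. By H\"older's inequality, the constant for the $L^1$ norm of the product is
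\[\lesssim\delta^{1/6}\delta'^{\,5/6}=(\delta'/\delta)^{1/3}(\delta\delta')^{1/2}.\qedhere\]
\end{proof}

\subsection{Moments as tests}

\begin{lem}\label{moments}
Let $(S,\varphi)$ be isolated at scale $w$ over $I$, and let $0\leq l\leq d$. There is a profile $\psi$ such that
\[w^{-l}\mu_l(x)=\int_\RR m(x,y)\,\psi\Big(x,\frac{y-\varphi(x)}w\Big)dy,\qquad x\in I.\]
\end{lem}

\begin{proof}
By symmetry we assume that $S$ lies in the upper half-plane. Put $v_\rho=(\rho-\varphi)/w$ and
\[\Omega(u)=\prod_{\rho\in S}(u-v_\rho(x))^{n_\rho},\qquad\Pi(u)=\prod_{\rho\notin S,\ \im\rho>0}\Big(\frac{u-v_\rho(x)}{1+|v_\rho(x_I)|}\Big)^{n_\rho}.\]
These polynomials have tame coefficients. Let $U$ be the union of the discs of radius $1/(10C)$ centred at the points $v_\rho(x)$, $\rho\in S$. As the group is isolated, we have $|u|\lesssim1$ and $|\Pi|\gtrsim1$ on $\overline U$. We also have $|\Omega|\gtrsim1$ on $\partial U$.

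Let $\Psi(u)=\int\eta(\tau)e^{iu\tau}d\tau$, where $\eta\geq0$ is smooth, has integral $1$ and is supported in $[c,2c]$. For a small constant $c>0$ we have $|\Psi-1|\leq1/2$ on $\overline U$. Moreover $\Psi$ decreases rapidly in the closed upper half-plane.

The Hermite interpolation polynomial of $u^l/(\Pi\Psi)$ at the zeros of $\Omega$ is
\[H(u)=\frac1{2\pi i}\int_{\partial U}\frac{v^l}{\Pi(v)\Psi(v)}\,\frac{\Omega(v)-\Omega(u)}{\Omega(v)(v-u)}\,dv.\]
The contour can be kept fixed when $x$ varies slightly, so $H$ has tame coefficients. Thus $\psi=H\Pi\Psi/(2\pi i)$ is a profile. We compute the integral of the statement by residues in the upper half-plane. The factor $\Pi$ cancels the poles outside $S$, and $H\Pi\Psi-u^l$ vanishes to order $n_\rho$ at $v_\rho$ for $\rho\in S$. This gives the formula.
\end{proof}

\begin{prop}\label{lower}
We have $\Lambda(m)\lesssim W(m)$.
\end{prop}

\begin{proof}
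Assume first that $n=\deg_yP-\deg_yQ\geq0$. Take $L(x,y)=(x_1+cx,Y(y+3))$, with $x_1$ generic and $c$ small. As $Y\to\infty$, $Y^{-n}m\circ L$ tends uniformly on $[-2,2]^2$ to a function without zeros. So $W(m)=\infty$.

Assume now $\deg_yP<\deg_yQ$. Let $\chi_j(y)=\chi_0(y-j)$, $j\in\ZZ$, be a smooth partition of unity with $\chi_0$ supported in $(-1,1)$. Let $\Xi$ be a Schwartz function supported in $|x|\leq1$. On the support of $\chi_j\Xi$, a translate of $\chi$ equals $1$. So, for every $L$,
\begin{equation}\label{test}
\Big|\int(m\circ L)\,\Xi\Big|\lesssim|\det L|^{-\sigma}W(m)\sum_j\|(\chi_j\Xi)^\vee\|_{r'},
\end{equation}
provided that the integral converges absolutely, as it will below.

Let $(S,\varphi)$ be isolated at scale $w$, and let $h=w^{-l-1}|\mu_l(x_I)|$. We use the map \eqref{normalize} and the normalized variables, and we take
\[\Xi_w(x,y)=\eta(x)\,\psi\big(x,(y-\varphi(x))/\delta\big).\]
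Here $\psi$ is given by Lemma \ref{moments}, and $\eta\geq0$ is a fixed bump function on $(-1/2,1/2)$. As $\mu_l$ is almost constant, the left side of \eqref{test} is $\approx h\delta$.

By \eqref{kernel}, $\|\Xi_w^\vee\|_{r'}\lesssim\delta^{2/r-1/2}$, which bounds the terms with $|j|\leq10$. For the other terms, $\chi_j\Xi_w$ and its derivatives are $O((\delta/|j|)^{10})$. Hence
\[h\,(|I|\kappa_w)^\sigma\delta^{3/2-2/r}\lesssim W(m).\]
The same argument applies to the concentric subinterval of length $\delta^{1/2}|I|$, over which the width $w$ is flat. It gives
\[h\,(|I|\kappa_w)^\sigma\delta^{3\sigma/2}=h\,(\delta^{1/2}|I|w)^\sigma\lesssim W(m).\]
The two estimates together say that $hN(w)\lesssim W(m)$.

In the critical case we take $l=0$ and $\Xi=\sum_w\Xi_w$, the sum being over the $n$ isolating scales $w<\kappa$. The map $L$ is the same for all of them, and so is the integral of $(m\circ L)\Xi_w$. So the left side of \eqref{test} is $\approx n|\mu_0(x_I)|/\kappa$. The functions $\Xi_w^\vee$ have norm $\lesssim1$ in $L^{4/3}$. They are supported in the sets $|t|\approx\kappa/w$, which have bounded overlap. Hence the sum in \eqref{test} is $\lesssim n^{3/4}$, and $n^{1/4}(|I|\kappa)^\sigma|\mu_0(x_I)|/\kappa\lesssim W(m)$.
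\end{proof}

\subsection{Decomposition along the clusters of poles}
From now on $\Lambda=\Lambda(m)<\infty$. We shall replace each cluster of poles by one simple pole with the same total residue, a device familiar from the multipole method \cite{GR}.

\begin{prop}\label{decomposition}
For each $I$ there is a uniformly convergent expansion
\[\mathbf 1_Im=\sum_\varphi\sum_{k\in\ZZ}h_{\varphi,k}B_{\varphi,k},\]
where $\varphi$ runs over the real parts of the poles, $h_{\varphi,k}\geq0$, and $B_{\varphi,k}$ is elementary of width $2^k$ along $\varphi$ over $I$. For each $\varphi$, the numbers $\nu_k=h_{\varphi,k}N(2^k)$ satisfy:
\begin{enumerate}
\item $\sup_k\nu_k\lesssim\Lambda$ and $\sum_{2^k\geq\kappa}\nu_k\lesssim\Lambda$;
\item $\sum_k\nu_k\lesssim\Lambda$ if $\gamma\neq1$;
\item $\sum_k\nu_k^4\lesssim\Lambda^4$ if $(p,q)$ is critical.
\end{enumerate}
\end{prop}

\begin{proof}
The conclusion is stable under sums of $O(1)$ terms. For a set $S$ of poles, let $m_S$ be the sum of the principal parts of $m(x,\cdot)$ at these poles. Since $\deg_yP<\deg_yQ$, the function $m$ is the sum of its principal parts. By symmetry, it suffices to treat the sum $m_+$ of those in the upper half-plane. Below we only consider upper poles.

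\smallskip
$\star$ \emph{Clusters.} We call $w\in2^\ZZ$ \emph{generic} if none of the numbers $\im\rho(x_I)$ and $|\rho(x_I)-\rho'(x_I)|$ lies in $[w/100,100w]$. At most $14d^2$ scales are not generic. At a generic scale, a pole is \emph{low} if $\im\rho(x_I)<w/100$, and \emph{high} otherwise.

The relation $|\rho(x_I)-\rho'(x_I)|<w/100$ is an equivalence relation on the low poles. Its classes are the \emph{clusters}. At $x_I$, a cluster is at distance more than $100w$ from every other pole. We mark each cluster $S$ by the real part $\varphi_S$ of one of its elements, and we denote its moment $\mu_0$ by $c_S$. Then $(S,\varphi_S)$ is isolated at scale $w$. We put
\[m^w=m_{\{\text{high poles}\}}+\sum_{S\text{ cluster}}\frac{c_S(x)}{y-\varphi_S(x)-iw}.\]

The generic scales form $O(1)$ runs of consecutive powers of $2$, and the clusters do not change along a run. On the first run $m^w=m_+$. On the last run all poles form one cluster, and $m^w\to0$ as $w\to\infty$. By telescoping, $m_+$ is a sum of $O(1)$ terms of two kinds.

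An \emph{edge term} comes from a run with ends $w\leq w'\leq\infty$ and a cluster $S$ of this run. It is
\[c_S\Big(\frac1{y-\varphi_S-iw}-\frac1{y-\varphi_S-iw'}\Big),\]
the last fraction being $0$ if $w'=\infty$.

A \emph{vertex term} comes from the last scale $w$ of a run, the first scale $w'\leq Cw$ of the next run, and a cluster $S'$ at scale $w'$. It is
\[G=m_{S_0}+\sum_{S\subset S'}\frac{c_S}{y-\varphi_S-iw}-\frac{c_{S'}}{y-\varphi_{S'}-iw'}.\]
Here $S$ runs over the clusters at scale $w$ contained in $S'$, and $S_0$ is the set of poles of $S'$ which are high at scale $w$.

We write each term as $\int_0^\infty a(x,t)e^{-i(y-\varphi(x))t}dt$, and we insert a smooth partition of unity $1=\sum_k\zeta(2^kt)$, with $\zeta$ supported in $[1/2,2]$. The $k$-th piece is $h_k$ times an elementary multiplier of width $2^k$. Here $h_k$ is any number which bounds, up to constants, the function $2^{-k}a(x,2^{-k}\tau)\zeta(\tau)$ and its derivatives with respect to $\tau$ and $x/|I|$.

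\smallskip
$\star$ \emph{Edge terms.} Here $\varphi=\varphi_S$ and $a=ic_S(x)(e^{-wt}-e^{-w't})$. So we can take
\[h_k=|c_S(x_I)|\,2^{-k}\min\big(1,\ (2^k/w)^{10},\ w'/2^k\big).\]
For $w\leq2^k\leq w'$ the cluster is isolated at scale $2^k$, hence $\nu_k\leq\Lambda$. In this range, the sequence $\nu_k$ is geometric of ratio $2^{\sigma-1}$ where $2^k\geq\kappa$, and geometric of ratio $2^{\gamma-1}$ where $2^k<\kappa$. Outside this range it decreases geometrically, because $N$ changes by a factor at most $2^{3/2}$ from one scale to the next. This proves (1) and (2).

In the critical case, the terms with $w\leq2^k\leq w'$ and $2^k<\kappa$ are all equal to $(|I|\kappa)^\sigma|c_S(x_I)|/\kappa$, and there are at most $n$ of them. So (3) follows from the definition of $\Lambda$.

\smallskip
$\star$ \emph{Vertex terms.} Here $\varphi=\varphi_{S'}$. Marked by $\varphi$, each of the groups $S'$, $S$ and $S_0$ (if it is not empty) is isolated at scale $w$. Let $h$ be the largest of the numbers $w^{-l-1}|\mu_l(x_I)|$ for these groups. Then $hN(w)\leq\Lambda$. If $h=0$, then $G=0$, so we assume $h>0$.

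Put $u=(y-\varphi)/w$ and $G=h\,g(x,u)$. The poles of $g$ are tame functions of $x$, with values in a fixed compact subset of the upper half-plane. Let $\Omega$ be the polynomial of Lemma \ref{moments} for $S_0$, and let $\mu_l$ be the moments of $S_0$. Expanding at $u=\infty$, we see that $\Omega\,m_{S_0}$ is the polynomial part of
\[\Omega(u)\sum_{l\leq d}w^{-l-1}\mu_l(x)\,u^{-l-1}.\]
It follows that $g(\cdot,v)$ is tame, uniformly for $v$ on a fixed contour $\Gamma$ in the upper half-plane which surrounds that compact set. For real $u$, Cauchy's formula gives
\[g(x,u)=\int_0^\infty\tilde g(x,\tau)e^{-iu\tau}d\tau,\qquad\tilde g(x,\tau)=\frac1{2\pi}\int_\Gamma g(x,v)e^{iv\tau}dv.\]
The function $\tilde g$ and its derivatives decrease exponentially in $\tau$. Moreover $\tilde g(x,0)=0$, because the residues of $G$ add up to $0$. As $a(x,t)=hw\,\tilde g(x,wt)$, we can take $h_k=h\,2^{-2|j|}$ for $2^k=2^jw$. Then $\nu_k\leq2^{-|j|/2}\Lambda$, which gives (1), (2) and (3).

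In both cases $\sum_kh_k<\infty$, so the expansion converges uniformly.
\end{proof}

\subsection{Summation over the scales and the intervals}

\begin{prop}\label{upper}
We have $\|m\|_{p,q}\lesssim\Lambda$.
\end{prop}

\begin{proof}
Let $\hat f\in C_c^\infty$. The sums over $k$ converge uniformly, and $\sum_I\mathbf 1_Im\hat f$ converges in $L^1$. By Fatou's lemma, it suffices to bound finite sums uniformly.

\smallskip
$\star$ We first show that $\|\mathbf 1_Im\|_{p,q}\lesssim\Lambda$ for each $I$. Fix $\varphi$. By Propositions \ref{linear} and \ref{decomposition}, the triangle inequality handles the flat terms, and also the curved terms if $\gamma\neq1$. It remains to sum the curved terms when $\gamma=1$.

Assume $\sigma=2/3$ and $r>4$. After the normalization \eqref{normalize}, which multiplies all norms by the same factor, we may suppose $|I|=\kappa=1$ and $h_k\lesssim2^{-k}\Lambda$. For $(\tilde p,\tilde q)$ close to $(p,q)$ we have $\tilde\gamma=3\tilde\sigma/2$, so
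\[\|h_kB_k\|_{\tilde p,\tilde q}\lesssim2^{k(3\tilde\sigma/2-1)}\Lambda.\]
By Lemma \ref{bourgain}, the sum is of restricted weak type, with constant $\lesssim\Lambda$, at all nearby points of the line $\tilde\sigma=2/3$. Since $p<q$, the Marcinkiewicz theorem along this line \cite[Ch.~V]{SW} gives the strong type $(p,q)$.

Assume that $(p,q)$ is critical. By duality we may suppose $q=4$ and $p\leq12/11$. By Lemma \ref{bil2}, we can apply Lemma \ref{ortho} to $g_k=h_kB_k(D)f$, with $c_k\approx\nu_k\|f\|_p$. We conclude by Proposition \ref{decomposition}(3).

\smallskip
$\star$ There are $O(1)$ chains, so it remains to sum over one chain $(I_j)$. If $p\leq2\leq q$, the previous step and \eqref{LP} give
\[\Big\|\sum_j(\mathbf 1_{I_j}m)(D)f\Big\|_q\lesssim\Lambda\Big(\sum_j\|\pi_{I_j}f\|_p^2\Big)^{1/2}\lesssim\Lambda\|f\|_p.\]

If $2<p<q$, then $\gamma<1/2$. Fix $\varphi$ and one of the two types, flat or curved. Let $g_j$ be the sum of the terms $h_{\varphi,k}B_{\varphi,k}(D)f$ of this type over $I_j$. It does not change if $f$ is replaced by $\pi_{I_j}f$. By Lemma \ref{bil1} and Proposition \ref{decomposition}(2),
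\[\|g_jg_l\|_{q/2}\lesssim2^{-\eps|j-l|}\Lambda^2\|\pi_{I_j}f\|_p\|\pi_{I_l}f\|_p.\]
By Lemma \ref{ortho} and \eqref{LP},
\[\Big\|\sum_jg_j\Big\|_q\lesssim\Lambda\Big(\sum_j\|\pi_{I_j}f\|_p^q\Big)^{1/q}\lesssim\Lambda\|f\|_p.\]
The case $p<q<2$ follows by duality. This completes the proof of Theorem \ref{main}.
\end{proof}

\end{document}
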